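\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[text={33pc,605pt},centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T_N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\sC}{\mathsf C}
\newcommand{\sS}{\mathsf S}
\newcommand{\se}{\mathsf e}
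\newcommand{\ve}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Gaussian limits for convex lattice systems]{Gaussian scaling limits for convex lattice systems, close-packed crystals and random hives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a central limit theorem for vector-valued and higher order lattice fields whose Hamiltonian is a sum of convex functions of finite differences. The potentials may be flat on intervals, have corners, grow at any rate and take the value $+\infty$. The covariance of the limit is the Green function of an elliptic system. Its coefficients are the Hessian of the surface tension, which is shown to exist and to be positive definite. The key analytic ingredient is a coercivity estimate for the Helffer--Sj\"ostrand operator that needs neither moment conditions on its coefficients nor a maximum principle. As applications we obtain the scaling limits of hard-disk and hard-sphere crystals in the close-packing limit, and of uniformly random periodic hives.
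\end{abstract}

\maketitle

\section{Introduction}

A main motivation for studying random walks among time-dependent conductances comes from $\nabla\phi$ interface models. By the Helffer--Sj\"ostrand representation \cite{HS}, the covariance of an interface with convex potential $V$ is the annealed Green function of a walk with conductances $V''(\nabla\phi_t)$, where $\phi_t$ is the Langevin dynamics. For uniformly convex $V$, homogenisation of this walk shows that the interface scales to a Gaussian free field \cite{NS,GOS}. Andres, Chiarini and Slowik \cite{ACS} proved a local limit theorem for degenerate dynamic conductances under a moment condition, and this was used in \cite{AT} to treat unbounded $V''$.

This route has two limitations. For a hard constraint the conductances are zero or infinite, so no moment condition holds. And if the field is vector-valued, or the interaction involves higher differences, there is no random walk at all. The Helffer--Sj\"ostrand operator is then a system, without a maximum principle or a De~Giorgi theory. Both difficulties occur together in basic models, such as the hard-sphere crystal at close packing and the uniform measure on hives. In this paper we identify the scaling limit for a general class of convex systems that contains these models.

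\subsection{Setting and main result}
Let $d\ge2$ and consider fields $\phi:\Z^d\to\R^m$. Write $\nabla_i\phi(x)=\phi(x+e_i)-\phi(x)$, and $\nabla^l\phi$ for the collection of all differences of order $l$. An operator is \emph{local} if it is linear, commutes with translations and has finite range. Let $D=(D_1,\dots,D_J)$ be a local operator with non-zero scalar components $D_j$.

\begin{assumption}\label{ass:D}
There are $r\ge1$ and local operators $A_0,A_1$ such that
\[
D=A_0\nabla^r,\qquad \nabla^{r+1}=A_1\nabla D .
\]
\end{assumption}

This holds for $D=\nabla^r$ and, with $r=1$, for the symmetric gradient. If $Q$ is a polynomial of degree at most $r$, then $DQ$ is constant. These constants form the space of \emph{slopes} $\cV\subset\R^J$.

\begin{assumption}\label{ass:V}
For $j=1,\dots,J$ the potential $V_j:\R\to(-\infty,\infty]$ is convex and $0<\int e^{-V_j}<\infty$. On the interior $I_j$ of $\{V_j<\infty\}$ it is $C^2$ outside a finite set.
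\end{assumption}

For $u\in\cV\cap\prod_jI_j$ we study, on the torus $\T=(\Z/N\Z)^d$ and with $\phi(0)=0$, the measure
\begin{equation}\label{eq:model}
\frac1{Z_N(u)}\exp\Big(-\sum_{x\in\T}\sum_{j=1}^JV_j\big(u_j+D_j\phi(x)\big)\Big)\prod_{x\ne0}d\phi(x).
\end{equation}
We call $e=(x,j)$ a \emph{bond} and write $\eta(e)=u_j+D_j\phi(x)$. The following condition says that no term of the Hamiltonian is redundant.

\begin{definition}\label{def:adm}
The slope $u$ is \emph{admissible} if for each $j$ there are $b_j\in\overline{I_j}$ and a finitely supported $\psi_j$ with these properties. The function $V_j$ is not finite and affine on any neighbourhood of $b_j$. Moreover $u_j+D_j\psi_j(0)=b_j$, and $u_i+D_i\psi_j(x)\in I_i$ for all $(x,i)\neq(0,j)$.
\end{definition}

If $\cV=\R^J$, as in all examples below, then every $u\in\prod_jI_j$ is admissible (Lemma~\ref{lem:adm}). Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ denote the scalar product and norm of $\ell^2$. Our main result is the following.

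\begin{theorem}\label{thm:main}
Suppose that Assumptions~\ref{ass:D} and \ref{ass:V} hold and that $u$ is admissible.
\begin{enumerate}[(i)]
\item The surface tension $\sigma=-\lim_NN^{-d}\log Z_N$ exists and is $C^2$ in a neighbourhood of $u$ in $\cV$. Its Hessian $\bar a$ at $u$ is positive definite.
\item There is $C<\infty$ such that, for all large $N$ and all $g:\T\to\R^m$ of mean zero,
\[
\Var\langle g,\phi\rangle\le C\,\big\langle g,(D^*D)^{-1}g\big\rangle .
\]
\item Extend $\bar a$ to $\R^J$ by the identity on $\cV^\perp$. Let $g_N:\T\to\R^m$ have mean zero and satisfy
\[
\big\langle g_N,(D^*\bar aD)^{-1}g_N\big\rangle\to s^2,\qquad \|g_N\|\to0 .
\]
Then $\langle g_N,\phi\rangle$ converges, in law and with all moments, to a centred Gaussian variable of variance $s^2$.
\end{enumerate}
\end{theorem}

Let $\bar D$ be the homogeneous differential operator of order $r$ that agrees with $D$ on polynomials of degree at most $r$. Then $\bar L=\bar D^*\bar a\bar D$ is an elliptic system of order $2r$.

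\begin{corro}[Scaling limit]\label{cor:main}
Under the assumptions of Theorem~\ref{thm:main} the following hold.
\begin{enumerate}[(i)]
\item For smooth $g:\R^d/\Z^d\to\R^m$ of mean zero and $\tilde\phi=\phi-N^{-d}\sum_x\phi(x)$, the variables $N^{-d/2-r}\sum_xg(x/N)\cdot\tilde\phi(x)$ converge in law to a centred Gaussian of variance $\int g\cdot\bar L^{-1}g$.
\item Under any infinite-volume limit point of the law of $\eta$, and for $h\in C_c^\infty(\R^d;\R^J)$, the variables $n^{-d/2}\sum_xh(x/n)\cdot(\eta(x)-u)$ converge in law to a centred Gaussian of variance $\int\bar D^*h\cdot\bar L^{-1}\bar D^*h$.
\end{enumerate}
\end{corro}

Most earlier work concerns the scalar case $D=\nabla$, where Gaussian behaviour has been expected since \cite{BLL}. For uniformly convex potentials the $C^2$ regularity of $\sigma$ is due to Armstrong and Wu \cite{AW1}. Without uniform convexity, variance bounds were obtained in \cite{MaP,Da}. Scaling limits are known for $\inf V''>0$ \cite{AT}, for $V(s)=|s|$ \cite{AW2}, for a class of even non-convex potentials \cite{BS,BCS}, and for real Lipschitz functions on the triangular lattice \cite{OAI}. These proofs use scalar structure, such as a random walk representation or a Gaussian mixture.

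For systems, results are available for uniformly convex interactions, see \cite{Th} for the membrane model, and for smooth interactions at low temperature by renormalisation \cite{ABKM}. To our knowledge, no scaling limit was known for convex systems with hard constraints. Note that each term in \eqref{eq:model} depends on a single linear form. We do not treat terms such as $V(|\nabla_i\phi|)$ with $m\geq2$.

\subsection{The method}
We work with the variational form of the Helffer--Sj\"ostrand operator. Its energy has two parts: one weighted by $V''$, and one involving derivatives with respect to the field. The second part compensates for the degeneracy of the first.

The proof has three ingredients. The first is a product bound for the marginals of $\eta$. It comes from Pr\'ekopa's theorem \cite{Pr} and plays the role of Gaussian domination \cite{FSS}, without reflection positivity.

The second is coercivity. In most blocks the field can be deformed until a prescribed bond feels the curvature of its potential. Good blocks percolate, an idea also used in \cite{AW2}. The remaining holes are controlled by restricting the measure to a suitable line. This step replaces the maximum principle.

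The third is a homogenisation argument, in the spirit of the cutoff step in Varadhan's non-gradient method \cite{Va}. It needs deformations that move nearly violated constraints rigidly, as in the Mermin--Wagner arguments of \cite{Ri,MiP}. It shows that the Cram\'er--Rao inequality is asymptotically saturated, and Gaussianity then follows from Stein's characterisation.

\subsection{Close-packed crystals and random hives}\label{sec:ex}
In both examples $V_j(s)=s$ for $s\ge0$ and $V_j(s)=\infty$ for $s<0$. Since $\sum_xD_j\phi(x)=0$, the measure \eqref{eq:model} is the uniform distribution on the polytope $\{u+D\phi\ge0\}$.

\emph{Crystals.} Let $a_1,\dots,a_d$ be unit vectors with $a_i\cdot a_j=1/2$ for $i\neq j$. They generate the triangular lattice if $d=2$ and the face-centred cubic lattice if $d=3$. Put spheres of unit diameter at a dilation of this lattice by $1+\ve$, and displace them by $\ve\phi$. To first order in $\ve$ they do not overlap if
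\begin{equation}\label{eq:spheres}
u_a+a\cdot\big(\phi(x+a)-\phi(x)\big)\ge0,\qquad a\in\{a_i\}\cup\{a_i-a_j:i<j\},
\end{equation}
with $u_a=1$. Other positive $u$ describe strained crystals. This polytope is the classical close-packing limit of the hard-sphere crystal \cite{SW,SS}.

\emph{Hives.} On the triangular lattice with unit vectors $a+b+c=0$, take $m=1$ and
\begin{equation}\label{eq:hives}
D=(\nabla_a\nabla_b,\ \nabla_b\nabla_c,\ \nabla_c\nabla_a).
\end{equation}
Then $u+D\phi\ge0$ are the rhombus inequalities defining the hives of Knutson and Tao \cite{KT}. Random hives with periodic Hessian were studied in \cite{Na}. With prescribed boundary values they describe the spectrum of a sum of random matrices; see \cite{NaS,NST} for large deviations and concentration.

\begin{corro}\label{cor:ex}
Theorem~\ref{thm:main} and Corollary~\ref{cor:main} hold for both models and every $u$ with positive entries. In particular:
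\begin{enumerate}[(i)]
\item The displacement field \eqref{eq:spheres} scales to the Gaussian field of linear elasticity, with finite and non-degenerate elastic moduli. For $d\geq3$ the variance of $\phi(x)$ is bounded. For $d=2$ each component of $\phi(x)$ is asymptotically Gaussian as $|x|\to\infty$, with variance of order $\log|x|$.
\item For hives, $N^{-1}\tilde\phi(N\cdot)$ converges in the sense of Corollary~\ref{cor:main}(i) to a Gaussian field whose covariance is the Green function of an elliptic operator of order four.
\end{enumerate}
\end{corro}

Part (i) concerns the limiting polytope, not hard spheres at a fixed density.

\subsection{Structure of the paper}
Section~\ref{sec:pre} contains the a priori estimates. Coercivity is proved in Section~\ref{sec:coer} and the homogenisation step in Section~\ref{sec:hom}. The main results are deduced in Section~\ref{sec:proof}. Appendix~\ref{sec:korn} contains the proof of a discrete Korn inequality.

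\section{A priori estimates}\label{sec:pre}

\subsection{Setting and notation}
We translate the potentials so that the given admissible slope is $0$, and add constants so that $V_j\ge0$. Fix $\ve_*>0$ with $[-4\ve_*,4\ve_*]\subset I_j$ for all $j$. The slope $u$ now ranges over a small open ball $\cO\subset\cV$ around $0$. All estimates hold for large $N$, uniformly in $u\in\cO$. The constants $c,C$, also when they are exponents, may change from line to line and do not depend on $N$.

Distances are taken in the maximum norm, $B_n(x)$ is the ball of radius $n$, and $B_n=B_n(0)$. A bond $(x,j)$ is located at $x$. Its \emph{stencil} is $B_{r_0}(x)$, where $r_0$ is the range of $D$. Let $\Gamma(\La)$ be the set of bonds whose stencil meets $\La$. A set of bonds is \emph{separated} if their mutual distances exceed $2r_0$. Every set of bonds is a union of $C$ separated sets. We drop the index $j$ when it is determined by the bond.

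The kernel $\cP$ of $D$ on $\Z^d$ consists of polynomials of degree at most $r$, and contains those of degree less than $r$. Fix a linear map $p\mapsto Q_p$ from $\cV$ to homogeneous polynomials of degree $r$ with $DQ_p=p$. Put $\Phi=Q_u+\phi$, so that $\eta=D\Phi$. The $\sigma$-algebra $\cF_\La$ is generated by $\Phi|_\La$ modulo $\cP$. When a set $\La$ is given, $\xi$ denotes the configuration outside $\La$.

\begin{lemma}[Korn inequality]\label{lem:korn}
For each $\rho\ge1$ there are a linear map $P_\rho$ with values in $\cP$, and a kernel $\varphi_\rho$ supported in $B_{C\rho}$ with $|\nabla^l\varphi_\rho|\le C\rho^{-d-l}$ for $l\leq r$, such that the following holds for $0\le l<r$. Each component of $\nabla^l(\phi-\varphi_\rho*\phi)(x)$, and for $x\in B_{2\rho}$ each component of $\nabla^l(\phi-P_\rho\phi)(x)$, has the form
\[
\sum_{|e-x|\le C\rho}c_x(e)\,D\phi(e),\qquad |c_x(e)|\le C\rho^{r-l-1}(1+|e-x|)^{1-d}.
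\]
\end{lemma}

We also use translates of $P_\rho$. The following facts will be needed.
\begin{enumerate}[(K1)]
\item Let $\Sigma$ be a connected set of sites with $|D\phi|\le\beta$ within distance $C$ of $\Sigma$. Then for some $P\in\cP$ we have $|\phi-P|\le C|\Sigma|^{r+1}\beta$ within distance $3r_0$ of $\Sigma$. Indeed, apply Lemma~\ref{lem:korn} with a fixed large $\rho$ at each site. The polynomials at adjacent sites differ by $O(\beta)$ on a large cube.
\item If $\phi$ is supported in a ball of radius $n\geq 2$, or is $n$-periodic with $\phi(0)=0$, then $\max|\phi|\le n^C\max|D\phi|$. This follows by summing $\nabla^{r+1}\phi$.
\item If $|\nabla^l\chi|\le C\rho^{-l}$ for $l\le r$, then
\[
D(\chi h)(x)=\chi(x)Dh(x)+O\Big(\sum_{l<r}\rho^{l-r}\max_{B_C(x)}|\nabla^lh|\Big),
\]
and the error vanishes where $\chi$ is constant on the stencil.
\item The symbol of $D$ satisfies $|\hat D(k)z|\asymp|k|^r|z|$ for $k\in[-\pi,\pi]^d$, by Assumption~\ref{ass:D}.
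\end{enumerate}

We use three standard facts about log-concave laws. Their marginals are log-concave \cite{Pr}. Their Poincar\'e constant is at most a universal multiple of the trace of the covariance \cite{KLS,Bo}. Finally, the tails of any seminorm decay exponentially on the scale of its mean. Hence tight families have uniformly integrable moments.

\subsection{Smoothing and the Helffer--Sj\"ostrand formula}
Let $\delta=N^{-4d}$, and define $e^{-U_j}$ as the convolution of $e^{-V_j}$ with the centred Gaussian of variance $\delta^2$. Then $U_j$ is smooth, $0\le U_j''\le\delta^{-2}$ and $U_j(s)\ge(c|s|-C)_+$. As $N\to\infty$, $U_j\to V_j$ locally uniformly on $I_j$, and in $C^2$ near points where $V_j$ is $C^2$. Outside $\overline{I_j}$ we have $U_j\to\infty$. If $I_j$ is unbounded above, then $U_j'\le\sup V_j'$, and symmetrically.

Identify $\T$ with $\{0,\dots,N-1\}^d$. Suppose $0\in S\subset\T$, and that all but $CN^{d-1}$ sites $x\in S$ satisfy $x-e_i,\dots,x-(r+1)e_i\in S$ for some $i$. Let $\mathcal N_S(\phi)$ be the sum over these sites of the absolute value of the corresponding difference of order $r+1$, plus $N^{-C}\sum|\phi(x)|$ over the other sites of $S$. A triangular change of variables gives
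\begin{equation}\label{eq:NS}
\int e^{-c\,\mathcal N_S}\,d\phi|_{S\setminus\{0\}}\le\exp\big(C|S|+CN^{d-1}\log N\big).
\end{equation}
By (K2), $\mathcal N_{\T}(\phi)\le C\sum_e|D\phi(e)|$. So for all $u\in\R^J$ with $|u|\le2\ve_*$, the partition functions for $V$, $U$ and $U/2$ are at most $e^{CN^d}$. Restricting to $|\phi|\le c$ shows that they are at least $e^{-CN^d}$.

\begin{lemma}\label{lem:dom}
Let $Z(a)$ be the partition function with $\eta(e)$ replaced by $\eta(e)+a_e$.
\begin{enumerate}[(i)]
\item For either $V$ or $U$ there is $\tau\in\R^J$, $|\tau|\le C$, such that
\begin{equation}\label{eq:dom}
Z(a)\le Z(0)\exp\Big(-\sum_e\tau_ea_e\Big)\qquad\text{for all }a.
\end{equation}
For $U$ we have $\tau_e=\E\, U'(\eta(e))$ and $\E|\eta(e)|\le C$.
\item The ratio of the partition functions for $U$ and $V$ tends to $1$. The total variation distance between the law of $\phi$ for $U$ and the law of $(1-\sqrt\delta)\phi$ for $V$ tends to $0$.
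\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Pr\'ekopa's theorem $\log Z(a)$ is concave. It is translation invariant, so it increases when $a$ is replaced by its spatial average. For constant $a$, the convex function $-N^{-d}\log Z(a)$ is bounded near $0$. Let $\tau$ be a subgradient at $0$. The last bound follows by comparing the partition functions for $U$ and $U/2$ with Jensen's inequality.

(ii) The partition function for $U$ is a Gaussian average of $Z(a)$ for $V$. By (i) it is at most $(1+o(1))Z(0)$. Let $t=\sqrt\delta$. Convexity gives
\[
V_j(u_j+(1-t)s+a)\le V_j(u_j+s)+Ct\qquad\text{for }|a|\le\ve_*t .
\]
Hence $U_j(u_j+(1-t)s)\le V_j(u_j+s)+Ct$. Since $tN^d\to0$, both claims follow.
\end{proof}

If two centred log-concave laws on $\R$ are close in total variation, the ratio of their variances is close to $1$. It therefore suffices to prove Theorem~\ref{thm:main} for $U$. \emph{From now on $\PP$, $\E$ and $Z_N$ refer to $U$}, and $H=\sum_eU(\eta(e))$.

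Functions of $\phi$ are regarded as invariant under adding constants to $\phi$. We write $\partial_y$ for the gradient in $\phi(y)$, $\partial=(\partial_y)_{y\in\T}$ and $\partial^\La=(\partial_y)_{y\in\La}$. A \emph{vector field} is $v=Q_p+\chi$, where $p\in\cV$ and $\chi(x)\in H^1(\PP;\R^m)$ for $x\in\T$. It is \emph{periodic} if $p=0$. Its energy density, energy and score are
\begin{gather*}
\se_x(v)=|\partial v(x)|^2+\sum_jU_j''(\eta(x,j))\,|D_jv(x)|^2,\qquad \cE(v)=\E\sum_x\se_x(v),\\
\sS v=\sum_eU'(\eta(e))\,Dv(e)-\sum_x\partial_x\cdot\chi(x).
\end{gather*}
We write $\se^\La_x$ when $\partial$ is replaced by $\partial^\La$. Viewing $\partial v$ as a square matrix, set
\[
\cQ(v)=\E\Big[\operatorname{tr}\big((\partial v)^2\big)+\sum_eU''(\eta(e))\,Dv(e)^2\Big]\le\cE(v).
\]
For periodic $v$, integration by parts gives
\begin{equation}\label{eq:ibp}
\E[G\,\sS v]=\E\langle\partial G,v\rangle,\qquad \E(\sS v)^2=\cQ(v).
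\end{equation}

The function $H$ is convex with bounded Hessian, and $\PP$ satisfies a Poincar\'e inequality. So for centred $F\in H^1(\PP)$ the equation $\sS\,\partial G=F$ has a unique centred solution $G\in H^2(\PP)$. The field $v^F=\partial G$ has a symmetric derivative, and \eqref{eq:ibp} gives the Helffer--Sj\"ostrand formula
\begin{equation}\label{eq:HS}
\E F^2=\E\langle\partial F,v^F\rangle=\cE(v^F).
\end{equation}

Let $a_N(u)$ be the Hessian on $\cV$ of $\sigma_N=-N^{-d}\log Z_N$. Then $N^dp\cdot a_Np=\cQ(Q_p)-\Var(\sS Q_p)$. Expanding $\cQ(Q_p+\chi)$ with \eqref{eq:ibp} yields
\begin{equation}\label{eq:hess}
\cQ(v)=N^d\,p\cdot a_Np+\Var(\sS v)\qquad\text{for }v=Q_p+\chi .
\end{equation}
Let $v^p=Q_p-v^F$ with $F=\sS Q_p-\E\,\sS Q_p$. This field is translation covariant. For Lipschitz $G=G(\eta)$ with partial derivatives $G_e$, we obtain
\begin{equation}\label{eq:vp}
\E\,\se_x(v^p)=p\cdot a_Np,\qquad \E\,Dv^p=p,\qquad \frac d{dt}\Big|_{t=0}\E_{u+tp}G=\E\sum_eG_e\,Dv^p(e).
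\end{equation}

\subsection{A product bound for marginals}

\begin{lemma}\label{lem:dens}
If $T$ is separated, the density of $(\eta(e))_{e\in T}$ is at most $\prod_{e\in T}q(s_e)$, where $q_j(s)=C\exp(-U_j(s)+\tau_js)$. If $0\in S\subset\T$, the density of $\phi|_{S\setminus\{0\}}$ is at most $C^{|S|}$.
\end{lemma}

\begin{proof}
Moving $s$ towards $0$ by at most $\ve_*$ increases $U$ by at most $C$. Hence
\begin{equation}\label{eq:avg}
\int_{-2\ve_*}^{2\ve_*}e^{-U(s+t+a)}\,da\ge c\,e^{-U(s)}\qquad\text{for all }s\text{ and }|t|\le\ve_* .
\end{equation}
For each $e\in T$ pick a scalar coordinate $y_e$ of $\phi$, not at the origin, on which $\eta(e)$ depends. Fix $s\in\R^T$. In \eqref{eq:dom} take $a_e=-s_e$ on $T$. On the other bonds that depend on some $y_e$, average over independent uniform $a_e\in[-2\ve_*,2\ve_*]$. Put $a_e=0$ elsewhere. The right side is at most $C^{|T|}Z(0)\prod_Te^{\tau_es_e}$.

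Given the remaining coordinates, let $\phi^s$ be the configuration with $\eta|_T=s$. On the left side restrict each $y_e$ to a small interval around its value in $\phi^s$, so that no bond moves by more than $\ve_*$. By \eqref{eq:avg} the left side is at least
\[
c^{|T|}\int\exp\Big(-\sum_{e\notin T}U\big(u+D\phi^s(e)\big)\Big),
\]
integrated over the remaining coordinates. Up to a Jacobian $e^{O(|T|)}$, this integral is $Z(0)\prod_Te^{U(s_e)}$ times the density at $s$. The second claim follows in the same way, with $T=\emptyset$ and all coordinates in $S\setminus\{0\}$ in place of the $y_e$.
\end{proof}

Let $e=(x,j)$ and $\La=B_\rho(x)$, $\rho\geq r_0$. We call $\xi$ \emph{$\kappa$-flexible} for $e$ if it has an extension in which $\eta(e)=b_j$, while all other bonds of $\Gamma(\La)$ satisfy $|\eta|\le1/\kappa$ and $\dist(\eta,\R\setminus I)\ge\kappa$.

\begin{lemma}\label{lem:flex}
If $\xi$ is $\kappa$-flexible for $e$, then, with constants depending on $\rho$ and $\kappa$,
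\[
\E\big[|U'(\eta(e))-\tau_e|\,\big|\,\xi\big]\ge c,\qquad
\E\big[|F|^2\,\big|\,\xi\big]\le C\,\E\big[U''(\eta(e))|F|^2+|\partial^\La F|^2\,\big|\,\xi\big].
\]
\end{lemma}

\begin{proof}
Fix a small $\ve>0$. There is an interval $I'\subset[b_j-\ve,b_j+\ve]$ of length at least $c$, on which $U_j\le C$ and on which $U_j$ has uniform distance at least $c$ from affine functions. If $V_j$ is not affine on $I_j\cap(b_j-\ve,b_j+\ve)$, a fixed compact interval will do. Otherwise $b_j$ is an endpoint of $I_j$. Then we let $I'$ run from an interior point to the first point beyond it where $U_j$ exceeds the affine function by $1$. In either case $\int_{I'}U_j''\ge c$ and $\int_{I'}|U_j'-\tau_j|\ge c$. In particular
\begin{equation}\label{eq:1d}
\sup_{I'}|F|^2\le C\int_{I'}\big(U_j''|F|^2+|F'|^2\big).
\end{equation}

Choose a coordinate $y$ on which $\eta(e)$ depends. Let $A$ be the event that $\eta(e)\in I'$ and that all other coordinates in $\La$ are within $\ve$ of the given extension. On $A$ the terms of $H$ in $\Gamma(\La)$ are bounded. By (K2) and $U\ge c|s|-C$, the conditional density on $A$ lies between $c$ and $C$, and the conditional variances are bounded. This gives the first claim and $\PP[A\,|\,\xi]\ge c$. By the Poincar\'e inequality,
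\[
\E[|F|^2\,|\,\xi]\le C\,\E\big[\one_A|F|^2+|\partial^\La F|^2\,\big|\,\xi\big].
\]
Now apply \eqref{eq:1d} in the variable $y$.
\end{proof}

\begin{lemma}\label{lem:q}
We have $q_j(s)\le C\exp\big(-c|s|-cU_j(s)\big)$ and $\E|U'(\eta(e))|\le C$.
\end{lemma}

\begin{proof}
Take $\La=B_\rho$ containing the support of $\psi_j$. The vector $\eta|_{\Gamma(\La)}$ is log-concave with mean $u$ and bounded moments. Every weak limit has its mean in its support. So for fixed $\ve>0$, and $\cO$ small enough, $|\eta|\le\ve$ on $\Gamma(\La)$ with probability at least $c$. On this event, adding $\psi_j$ and adjusting one coordinate shows that $\xi$ is flexible for $(0,j)$. Thus $\E|U_j'-\tau_j|\ge c$, and since $\E\, U_j'=\tau_j$, also $\E(U_j'-\tau_j)_\pm\ge c/2$.

If $I_j$ is unbounded above and $\sup V_j'<\infty$, it follows that $\sup V_j'\ge\tau_j+c/2$. In the other cases we use $|\tau|\le C$. In all cases there is a fixed $s_0$ with $U_j'(s_0)\ge\tau_j+c/4$. The same holds on the left, so $U_j(s)-\tau_js\ge c'|s|-C$. As $\tau$ is bounded, this gives the first claim. The second follows because $\int|U_j'-\tau_j|\,q_j=2\max q_j$.
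\end{proof}

We say that an event has \emph{weight} at most $\ve$ in $\La$ if it is covered by events $\{\eta|_T\in A\}$, with $T$ separated and located in $\La$, such that the integrals $\int_A\prod_Tq$ sum to at most $\ve$. By Lemma~\ref{lem:dens}, \emph{if the sets $\La_i$ are at mutual distance more than $2r_0$, the joint probability of such events is at most the product of their weights}.

Call two bonds adjacent if their distance is at most $4r_0$. For each $j$ choose compact sets $\cJ_j\subset\operatorname{int}\cJ'_j$ inside the open set where $V_j$ is $C^2$, with $\int_{\R\setminus\cJ_j}q_j$ small. A connected set of $k$ bonds contains a separated set of size $k/C$, and at most $C^k$ such sets contain a given bond. So we can arrange that, for each bond $e$,
\begin{equation}\label{eq:peierls}
\begin{gathered}
\text{the event that $e$ lies in a connected set of $k$ bonds with $\eta\notin\cJ$}\\
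\text{has weight at most $e^{-k}$ in $B_{Ck}(e)$.}
\end{gathered}
\end{equation}
A bond is \emph{bad} if $\eta(e)\notin\cJ'$. At most one cluster of bad bonds comes within distance $2r_0$ of a site $x$. Let $n_x$ be $2$ plus its size. For a connected set $\sC$ of bonds, let $\sC^+$ be the union of the stencils and $x_\sC$ the lexicographically first location. Let $P_\sC$ be the map $P_\rho$ centred at $x_\sC$, with $\rho=5r_0|\sC|$.

\section{Coercivity without a maximum principle}\label{sec:coer}

The aim of this section is the following estimate.

\begin{theorem}\label{thm:coer}
There are translation covariant events $\cG_n(x)$, $n\le N/C$, such that for every vector field $v$ and every bond $e$ at $x$,
\begin{equation}\label{eq:coer}
\E\big[\one_{\cG_n(x)}|Dv(e)|^2\big]\le n^C\sum_{y\in B_{2n}(x)}\E\,\se_y^{B_n(x)}(v).
\end{equation}
Let $\nu_x$ be the least $n$ for which $\cG_n(x)$ occurs, or $N$ if there is none. Put $\mathsf n_x=\max(n_x,\nu_x)$. If $k_i\le k\le N/C$ and the sites $x_i$ are at mutual distance at least $Ck$, then
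\begin{equation}\label{eq:tail}
\PP\big[\mathsf n_{x_i}>k_i\text{ for all }i\big]\le\prod_iCe^{-ck_i}.
\end{equation}
\end{theorem}

\subsection{Good blocks}
Let $R$ be a large odd integer and $K$ a large constant. A site $x$ is \emph{good} if the following hold in $B_{CR}(x)$.
\begin{enumerate}[(G1)]
\item All bonds satisfy $|\eta|\le\log^2R$ and $\dist(\eta,\R\setminus I)\ge R^{-2d}$.
\item Every connected set of bad bonds has size less than $\log^2R$.
\item In every cube of side $\lfloor R^{1/4}\rfloor$ the average of $|\eta|$ is at most $K$.
\end{enumerate}

\begin{lemma}\label{lem:glue}
The event that $x$ is not good has a weight in $B_{CR}(x)$ that tends to $0$ as $N\to\infty$ and then $R\to\infty$. If $x$ is good and $|e-x|\le2R$, then the configuration outside $B_{3R}(e)$ is $R^{-2d}$-flexible for $e$.
\end{lemma}

\begin{proof}
For (G1) use Lemma~\ref{lem:q} and $\int_{\R\setminus I}q\to0$. For (G2) use \eqref{eq:peierls}. If (G3) fails for a cube of volume $M$, then $\sum_T|\eta|\ge KM/C$ for one of $C$ separated sets $T$. This has weight at most $C^Me^{-cKM}\le e^{-M}$. The first claim follows.

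For the second, let $e$ be located at $0$. Let $\mathsf g_j$ be the Minkowski functional of $I_j$. It is sublinear, $\mathsf g_j(s)\le C|s|$, and $\mathsf g\le1-c$ on $\cJ'$.

\textsc{Step 1.} For each bad cluster $\sC$ meeting $B_{2R}$, subtract $\ve\one_{\sC^+}(\Phi-P_\sC\Phi)$ from $\Phi$, where $\ve=(\log R)^{-C}$. On $\sC$ this multiplies $\eta$ by $1-\ve$, and it does not affect other bad bonds. By (G1), (G2) and Lemma~\ref{lem:korn}, the bonds that are not bad move by $o(1)$. Afterwards $\mathsf g(\eta)\le1-\ve$ throughout $B_{2R}$, and (G3) holds with a slightly larger constant.

\textsc{Step 2.} Let $\rho_k=4^{-k}R$. Let $0\leq\chi_k\leq 1$ equal $1$ on $B_{\rho_k/2}$, vanish outside $B_{\rho_k}$, and satisfy $|\nabla^l\chi_k|\le C\rho_k^{-l}$. Suppose $\rho_k\ge\sqrt R$. By (G1) and (G3),
\[
\sum_{|e'-y|\le C\rho_k}|\eta(e')|\,(1+|e'-y|)^{1-d}\le C\rho_k\qquad\text{for }y\in B_{2\rho_k}.
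\]
So Lemma~\ref{lem:korn} and (K3) give $D(\chi_k(\Phi-P_{\rho_k}\Phi))=\chi_k\eta+\mathsf r_k$. Here $\mathsf g(-\mathsf r_k)\le C_1$, with $C_1\geq 1$ independent of $R$, and the $\mathsf r_k$ are supported in disjoint annuli. Put
\[
\Phi'=\Phi-\sum_k\ve_k\chi_k(\Phi-P_{\rho_k}\Phi),\qquad t_k=\sum_{l<k}\ve_l,\qquad
\ve_k=\min\Big\{\frac{\max(t_k,\ve)}{2C_1},\,1-t_k\Big\}.
\]
On the $k$-th annulus,
\[
\mathsf g(D\Phi')\le(1-t_k)(1-\ve)+C_1\ve_k\le1-\ve/2,
\]
and between the annuli $\mathsf g(D\Phi')\le1-\ve$. The $t_k$ grow geometrically and reach $1$ after $O(\log\log R)$ steps. Hence $D\Phi'=0$ on $B_{\sqrt R}$, and $\Phi'+\psi_j$ is the required extension.
\end{proof}

\subsection{Rigidity along lines}
Let $\La=B_n(x)$, or let $\La=\T\setminus\{0\}$ and $n=N$. We call $\xi$ \emph{regular} if it has an extension $\phi^*$, with bond variables $\eta^*$, such that
\[
U(\eta^*(e)+s)\le n^{C_2}\qquad\text{for all }|s|\le n^{-C_2}\text{ and }e\in\Gamma(\La).
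\]
The constant $C_2$ is fixed in Section~\ref{sec:pfcoer}. In the second case $\xi$ is always regular, with $\phi^*=0$.

For regular $\xi$, convexity gives
\[
n^{-C_2}|U'(\eta)|+U(\eta)\le(\eta-\eta^*)\,U'(\eta)+n^{C_2}.
\]
By integration by parts, $\sum_{\Gamma(\La)}(\eta-\eta^*)U'(\eta)$ has conditional mean $m|\La|$. Using (K2) and log-concavity we obtain
\begin{equation}\label{eq:poly}
\E\Big[\|\phi-\phi^*\|^2+\sum_{e\in\Gamma(\La)}|U'(\eta(e))|\,\Big|\,\xi\Big]\le n^C .
\end{equation}
In particular the conditional Poincar\'e constant is at most $n^C$. Write $\bar v=\E[v\,|\,\xi]$ and $\cE_\xi(v)=\sum_{y\in B_{2n}(x)}\E[\se^\La_y(v)\,|\,\xi]$. Then
\begin{equation}\label{eq:poinc}
\sum_{y\in B_{2n}(x)}\E\big[|v(y)-\bar v(y)|^2\,\big|\,\xi\big]\le n^C\cE_\xi(v).
\end{equation}

\begin{lemma}\label{lem:line}
Let $\xi$ be regular and $\beta^2\ge\cE_\xi(v)$. Let $w$ be a deterministic function supported in $\La$. Suppose that every bond satisfies $Dw(e)=D\bar v(e)$ or $|Dw(e)|\le\beta$. Then $\|w\|\le n^C\beta$.
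\end{lemma}

\begin{proof}
By homogeneity let $\|w\|=1$ and $\beta<1$. Disintegrate the conditional measure along the lines $s\mapsto\phi+sw$. By \eqref{eq:poly}, \eqref{eq:poinc} and Markov's inequality, there is a line with two properties. On it, the variance of $s$ and the mean of $\sum_{\Gamma(\La)}|U'|$ are at most $n^C$. Moreover, the mean of $\sum_{y\in B_{2n}(x)}(|v(y)-\bar v(y)|^2+\se^\La_y(v))$ is at most $n^C\beta^2$.

On this line let $I'=\{s:H(s)\le\min H+1\}$. By convexity the density on $I'$ is at least $c/|I'|$. Hence $|I'|\le n^C$, and the one-dimensional Sobolev inequality gives $\sup_{I'}|Dv(e)-D\bar v(e)|\le n^C\beta$ for $e\in\Gamma(\La)$. We may assume that this is less than $\sqrt\beta/2$, since otherwise we are done.

Split $H=H_1+H_2$, where $H_1$ collects the bonds with $|Dw(e)|>\sqrt\beta$. For these bonds $Dw=D\bar v$, so $|Dv|\ge|Dw|/2$ on $I'$. Therefore
\[
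\int_{I'}H_1''\le4\int_{I'}\sum_{e\in\Gamma(\La)}U''|Dv(e)|^2\le n^C\beta^2,\qquad \int_{I'}|H_2'|\le n^C\sqrt\beta .
\]
But $H$ lies below its chord over $I'$ by $1$ at its minimum. Thus
\[
1\le|I'|\int_{I'}H_1''+\int_{I'}|H_2'|\le n^C\sqrt\beta . \qedhere
\]
\end{proof}

\subsection{Proof of the coercivity estimate}\label{sec:pfcoer}
\begin{proof}[Proof of Theorem~\ref{thm:coer}]
Let $x=0$, $\La=B_n$ and $n\ge n_0(R)$; for smaller $n$ put $\cG_n=\emptyset$. Tile space by blocks of side $R$ centred on $R\Z^d$. A block is good if its centre is good, and two blocks are $*$-adjacent if they touch. A block in $B_{n/2}$ is \emph{$\xi$-bad} if it is good with conditional probability less than $1/2$. Let $\mathcal K$ consist of the central block and the $*$-clusters of $\xi$-bad blocks that touch it. Let $\cG_n$ be the event that $\xi$ is regular and $\mathcal K\subset B_{n/4}$.

\textsc{Step 1.} Fix $\xi\in\cG_n$ and let $\beta^2=\cE_\xi(v)$. Let $e'$ be a bond within distance $R$ of a block in $B_{n/2}$ that is not $\xi$-bad. By Lemmas~\ref{lem:glue} and \ref{lem:flex}, $\E[\one_{\text{block good}}|Dv(e')|^2\,|\,\xi]\le C\beta^2$. With \eqref{eq:poinc} this gives $|D\bar v(e')|\le n^C\beta$.

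The exterior boundary of a finite $*$-connected set is $*$-connected \cite{DP,Ti}. The exterior boundary of $\mathcal K$ contains no $\xi$-bad block. By (K1) there is $P\in\cP$ with $|\bar v-P|\le n^C\beta$ within distance $3r_0$ of this boundary. Let $S$ be the union of $\mathcal K$ and its holes, and put $w=\one_S(\bar v-P)$. If the stencil of a bond lies in $S$, then $Dw=D\bar v$ there. For all other bonds $|Dw|\le n^C\beta$. Lemma~\ref{lem:line} gives $\|w\|\le n^C\beta$, and so $|D\bar v(e)|\le n^C\beta$. Together with \eqref{eq:poinc} this proves \eqref{eq:coer}.

\textsc{Step 2.} We show that the event that no $n\in[k/2,k]$ gives a regular $\xi$ has weight at most $Ce^{-ck}$ in $B_{Ck}$. By Lemma~\ref{lem:q}, up to such a weight we may assume $U(\eta)\le k$ on all bonds of $B_{Ck}$.

The \emph{layer} $n$ consists of the bonds whose stencil meets both $B_n$ and its complement. Suppose that all its bonds satisfy $U(\eta\pm k^{-2d})\le k$. Then $\Phi-\ve\one_{B_n}(\Phi-P_n\Phi)$, with $\ve=k^{-C}$, shows that $\xi$ is regular for a suitable $C_2$. Indeed, the bonds of the layer move by less than $k^{-2d}/2$. Those inside are multiplied by $1-\ve$, and $U((1-\ve)\eta+s)\le U(\eta)+C$ for $|s|\le\ve_*\ve$.

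The set of $s$ with $U(s)\le k<\max_\pm U(s\pm k^{-2d})$ has length at most $2k^{-2d}$. So the event that $ck$ well-spaced layers all fail has weight at most $(Ck^{d-1-2d})^{ck}$.

\textsc{Step 3.} Let $\mathcal H_n$ be the event that there is a self-avoiding $*$-path of at least $cn/R$ blocks in $B_{n/2}$, starting next to the central block, of which at least a quarter are not good. By Lemma~\ref{lem:glue} and path counting, we can fix $R$ so that $\mathcal H_n$ has weight at most $Ce^{-cn}$ in $B_n$. If $\mathcal K\not\subset B_{n/4}$, there is such a path of $\xi$-bad blocks, and then $\PP[\mathcal H_n\,|\,\xi]\ge1/3$.

Now use Step~2 and \eqref{eq:peierls}. The event $\{\mathsf n_x>k\}$ is covered by an event of weight $Ce^{-ck}$ in $B_{Ck}(x)$ and the events $\{\PP[\mathcal H_n\,|\,\xi]\ge1/3\}$, $k/2\le n\le k$. Bound the indicator of each of the latter by $3\,\PP[\mathcal H_n\,|\,\xi]$. For distant balls the Markov property lets us remove all the conditionings simultaneously. The product rule for weights then gives \eqref{eq:tail}.
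\end{proof}

\begin{corro}\label{cor:BL}
For $1\le s<2$ and $v=Q_p+\chi$, with constants depending on $s$,
\begin{equation}\label{eq:Ls}
\|Dv(e)\|_{L^s(\PP)}^2\le C\sum_xe^{-c|x-e|}\,\E\,\se_x(v)+Ce^{-cN}|p|^2 .
\end{equation}
Moreover $a_N\ge c$, and for Lipschitz $G=G(\eta)$,
\begin{equation}\label{eq:BL}
\Var G\le C\sum_e\|G_e\|^2_{L^3(\PP)} .
\end{equation}
\end{corro}

\begin{proof}
Let $e$ be located at $x$. Decompose according to the value of $\nu_x$, and use H\"older's inequality with \eqref{eq:coer} and \eqref{eq:tail}. On $\{\nu_x=N\}$ apply Lemma~\ref{lem:line} on the torus to $\chi$, with $w=\bar\chi-\bar\chi(0)$. It gives $\E|D\chi(e)|^2\le N^C\cE(\chi)\le N^C(\cE(v)+|p|^2)$. This proves \eqref{eq:Ls}. Taking $v=v^p$ and using \eqref{eq:vp} gives $a_N\ge c$. For centred $G$, by \eqref{eq:HS} and \eqref{eq:Ls} with $s=3/2$,
\[
\Var G=\E\sum_eG_e\,Dv^G(e)\le C\Big(\sum_e\|G_e\|_{L^3}^2\Big)^{1/2}(\Var G)^{1/2}. \qedhere
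\]
\end{proof}

\section{Homogenisation}\label{sec:hom}

\subsection{Adapted fields and cell corrections}
A deterministic deformation violates the hard constraints, so its energy is not bounded in $N$. We therefore make it rigid on bad clusters. Choose Lipschitz functions $0\le\ell_j\le1$ that equal $1$ near $\cJ_j'$ and have compact support in the set where $V_j$ is $C^2$. Put $\ell_e=\ell(\eta(e))$, so that $U''(\eta(e))\ell_e^2\le C$. For $t\in(0,1)$, a \emph{$t$-cluster} is a cluster of bonds with $\ell_e<t$. For deterministic $f$ with $Df$ periodic, define
\[
\cM f=f-\int_0^1\sum_{\sC}\one_{\sC^+}(f-P_\sC f)\,dt ,
\]
where the sum runs over the $t$-clusters of size at most $\sqrt N$. The difference $\cM f-f$ depends only on $Df$, and linearly. We claim that
\begin{equation}\label{eq:M}
|\cM f-f|(x)+|D\cM f(x)|+\se_x(\cM f)^{1/2}\le n_x^C\max_{|e-x|\le Cn_x}|Df(e)| .
\end{equation}
The first two terms are bounded by Lemma~\ref{lem:korn}. The value $\cM f(x)$ is locally a function of the $\ell_e$ on the bad cluster near $x$. Changing one of these by $\ve$ changes the integrand only on a set of $t$ of length $\ve$. This bounds $\partial\cM f(x)$. If $n_x\le\sqrt N$ and $e$ is located at $x$, then the levels $t>\ell_e$ contribute nothing to $D\cM f(e)$. So the bound on $D\cM f(e)$ gains a factor $\ell_e$. If $n_x>\sqrt N$, use $U''\le\delta^{-2}\le n_x^C$. This proves \eqref{eq:M}. With \eqref{eq:peierls} we get
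\begin{equation}\label{eq:M2}
\E\big[|\cM f-f|^2(x)+\se_x(\cM f)\big]\le C\sum_ee^{-c|x-e|}|Df(e)|^2 .
\end{equation}
In particular $a_N\le C$, by \eqref{eq:hess}.

A \emph{cell} $\square$ is a cube of side $L$, where $L$ is large and fixed as $N\to\infty$. Let $\square^\circ$ be the set of its sites at distance more than $2r_0$ from the complement, and let $\partial^\circ=\partial^{\square^\circ}$. Let $0\le\ell'\le1$ be Lipschitz, equal to $1$ on $\cJ$ and to $0$ outside $\cJ'$. Put
\[
\theta_1=\min_T\max_{e\in T}\ell'(\eta(e)),
\]
where $T$ runs over the connected sets of $\lceil\log^2L\rceil$ bonds with stencils in $\square$. If $\theta_1>0$, no such set consists of bad bonds. Also $|\partial\theta_1|\le C\one_{\{\theta_1<1\}}$, and by \eqref{eq:peierls} the probability of $\{\theta_1<1\}$ is smaller than any power of $L$.

A \emph{cell correction} is a bounded, $\cF_\square$-measurable vector field $W$ such that $W(x)=0$ unless $\theta_1>0$ and $\dist(x,\square^c)\ge\sqrt L$. Cell corrections form a linear space. Define the quadratic form
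\begin{align*}
\cE_\square(f,W)=\E\sum_{x\in\square}\Big[&\big|\partial\cM f(x)+\partial^\circ W(x)\big|^2\\
&+\sum_jU''_j(\eta(x,j))\,\big|D_j(\cM f+W)(x)\big|^2\Big].
\end{align*}
It ignores the derivatives of $W$ at the boundary of the cell. The next lemma shows that this is legitimate.

\begin{lemma}\label{lem:tile}
For disjoint cells with corrections $W_\square$,
\[
\cQ\Big(\cM f+\sum_\square W_\square\Big)\le\sum_\square\cE_\square(f,W_\square)+\sum_{x\text{ in no cell}}\E\,\se_x(\cM f).
\]
In particular, for $p\in\cV$ and every cell correction $W$,
\begin{equation}\label{eq:tile}
p\cdot a_Np\le L^{-d}\cE_\square(Q_p,W)+C|p|^2L/N .
\end{equation}
\end{lemma}

\begin{proof}
Let $v=\cM f+\sum W_\square$. In $\operatorname{tr}((\partial v)^2)$ the entry $\partial_yv(x)$ is multiplied by $\partial_xv(y)$. Suppose that $\partial_yW_\square(x)\ne0$ with $y\notin\square^\circ$. Then $y\in\square\setminus\square^\circ$, $\dist(x,\square^c)\ge\sqrt L$, and almost surely $\theta_1>0$. No bad cluster then comes near both $x$ and $y$, so $\partial_xv(y)=\partial_x\cM f(y)=0$. Deleting these derivatives thus leaves the trace unchanged. Now bound the trace by the squared Hilbert--Schmidt norm. For \eqref{eq:tile}, tile all but a fraction $CL/N$ of $\T$ by translates of $W$, and use \eqref{eq:hess} and \eqref{eq:M2}.
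\end{proof}

\begin{lemma}\label{lem:LD}
For every $\gamma$ there is $K$ with the following property. For large $N$, outside an event of probability smaller than any power of $L$,
\[
\max_{x\in\square}\mathsf n_x\le\log^2L\qquad\text{and}\qquad L^{-d}\sum_{x\in\square}\mathsf n_x^\gamma\le K .
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:tail}. Let $k=\log^2L$, $t=k^{-\gamma}$ and $X_x=\mathsf n_x^\gamma\one_{\{\mathsf n_x\le k\}}$. Split $\square$ into sublattices of spacing $Ck$, each with $M\asymp(L/k)^d$ sites. On each of them \eqref{eq:tail} gives $\E\prod(1+tX_x)\le(1+Ct)^M$. Since $1+tX_x\ge e^{tX_x/2}$, we get $\PP[\sum X_x\ge KM]\le e^{-tM}\le e^{-L}$ for large $K$ and $L$.
\end{proof}

\subsection{Localisation of correctors}
We now allow complex vector fields, with moduli in all energies. Let $T_x$ denote translation of the configuration.

\begin{prop}\label{prop:loc}
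Let $u_N,u_N'\to u\in\cO$ and $k_N\to0$. Let $v_N$ be vector fields for the slope $u_N$, periodic unless $k_N=0$. Suppose that
\[
Dv_N(x)=e^{\mathrm ik_N\cdot x}\,\omega_N\circ T_x,\qquad \E\,\omega_N\to p\in\cV\otimes\mathbb C,
\]
and that $\E\,\se_x(v_N)$ does not depend on $x$ and tends to $E<\infty$. Then along a subsequence the following holds. For every $\ve>0$, all large $L$, and all $N$ large depending on $L$, there is a cell correction $W$ for the slope $u_N'$ with
\[
|W|\le L^C,\qquad \cE_\square(Q_p,W)\le(E+\ve)L^d .
\]
\end{prop}

\begin{proof}
Fix $1<s<2<s'$ with $1/s-1/s'<1/d$. We write $\|\cdot\|_{s}$ for $\ell^s$ norms normalised by the volume $L^d$. By \eqref{eq:Ls}, $\omega_N$ is bounded in $L^s(\PP)$. Also $\partial\omega_N$ is bounded in $L^2(\PP)$. Terms $o(1)$ vanish as $N\to\infty$ and then $L\to\infty$.

\textsc{Step 1: a limit.} Let $\La$ be a box and $G\in H^1$ bounded. The density of the image of $G\,\PP$ on $\R^{m\La}/\cP$ has partial derivatives of $L^1$ norm at most $\E[|\partial_yG|+|G|\,|\partial_yH|]$. By Lemma~\ref{lem:q}, $\E|\partial_yH|\le C$, and by Lemma~\ref{lem:korn} these measures are tight. Apply the compactness of $BV$ in $L^1_{\rm loc}$ to $G=1$ and to truncations of $Dv_N(e)$. Along a subsequence, for all $\La$ and $e$, the $\cF_\La$-marginals of $\PP$ and of $Dv_N(e)\,\PP$ converge in total variation.

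The limits define a translation invariant law $\PP_\infty$ and, by martingale convergence, a stationary field $\omega\in L^s(\PP_\infty)$ with mean $p$. The bound \eqref{eq:BL}, with $L^\infty$ norms on the right, passes to $\PP_\infty$ for bounded local Lipschitz functions. By \eqref{eq:vp} and \eqref{eq:Ls}, expectations of such functions are Lipschitz in the slope, uniformly in $N$. So the marginals for $u_N'$ have the same limits, again in total variation.

\textsc{Step 2: conditioning.} Let $\Pi$ be the orthogonal projection of $\ell^2(\square)$ onto the complexification of $\cP$. On $\square$ put
\[
w=\E\big[v_N-\Pi v_N\,\big|\,\cF_\square\big]+\Pi Q_p .
\]
For $y\in\square^\circ$ the function $\partial_yH$ is $\cF_\square$-measurable. Hence $\partial^\circ$ commutes with the conditional expectation. For other $y$ the derivative $\partial_yw$ exists in $L^2$, since $\Var(\partial_yH\,|\,\cF_\square)\le C\delta^{-2}$ by Pr\'ekopa's theorem. Jensen's inequality gives
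\begin{equation}\label{eq:w}
\E\Big[\sum_{x\in\square}|\partial^\circ w(x)|^2+\sum_{e:\,\text{stencil in }\square}U''|Dw(e)|^2\Big]\le(E+o(1))L^d .
\end{equation}

We claim that $Y=L^{-r}\|w-Q_p\|_2$ tends to $0$ in probability. Since $w-Q_p=(1-\Pi)\,\E[v_N-Q_p\,|\,\cF_\square]$, Lemma~\ref{lem:korn}, Step~1 and Jensen's inequality give
\[
\limsup_N\E Y\le L^{-r}\,\E_\infty\Big\|\sum_ec_\cdot(e)\,(\omega(e)-p_e)\Big\|_2 .
\]
Write $\omega-p=\omega'+\omega''$, where $\omega'$ consists of the translates of a centred, bounded, local Lipschitz function, and $\omega''$ is small in $L^s(\PP_\infty)$. By \eqref{eq:BL}, the variance of $\sum_ec_x(e)\omega'(e)$ is at most a constant times $\sum_e|c_x(e)|^2\le CL^{2r-1}$. By Young's convolution inequality, $\omega''$ contributes at most $C\|\omega''\|_{L^s(\PP_\infty)}$. This proves the claim.

\textsc{Step 3: change of slope.} Let $\varrho$ be the density of the $\cF_\square$-marginal for $u_N'$ with respect to that for $u_N$. It is smooth, $\partial^\circ\varrho=0$, and $\varrho\to1$ in probability by Step~1. Multiply $w$ by a smooth, compactly supported function of the boundary variables $\Phi|_{\square\setminus\square^\circ}$ modulo $\cP$. We choose it with values in $[0,1]$, equal to $1$ with probability $1-o(1)$, and supported where $\varrho\le1+o(1)$. The new $w$ satisfies \eqref{eq:w} and $Y\to0$ for the slope $u_N'$. From now on we use this slope.

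\textsc{Step 4: gluing.} Let $\beta,\gamma>0$ be small. Choose $0\le\zeta\le1$ equal to $0$ within distance $\beta L$ of $\square^c$ and to $1$ beyond distance $2\beta L$, with $|\nabla^l\zeta|\le C_\beta L^{-l}$. Let $\theta=\theta_1\vartheta(Y)$, where $\vartheta$ decreases from $1$ at $\gamma e^{-1/\gamma}$ to $0$ at $\gamma$ and $|t\vartheta'(t)|\le\gamma$. Then $\PP[\theta<1]=o(1)$.

Put $h=w-\cM Q_p$. We use $h$ only at distance at least $\beta L/8$ from $\square^c$, and only on $\{\theta_1>0\}$. There it is $\cF_\square$-measurable, and $n_x\le C\log^2L$. Define
\[
W=\theta\,(\zeta h-\mathsf c),\qquad \mathsf c=\int_0^1\sum_\sC\one_{\sC^+}(h_\sC-P_\sC h_\sC)\,dt,\qquad h_\sC=(\zeta-\zeta(x_\sC))\,h ,
\]
where $\sC$ runs over the $t$-clusters within distance $\sqrt L$ of the support of $\zeta$. Since $Y\le\gamma$ on $\{\theta>0\}$, this is a cell correction with $|W|\le L^C$.

For $\dist(x,\square^c)\ge\beta L/2$ let
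\[
G(y)=\sum_{l<r}L^{l-r}|\nabla^lh(y)|,\qquad \Upsilon_x=n_x^C\max_{|y-x|\le Cn_x}G(y),
\]
and let $\Upsilon_x=0$ otherwise. Near $\sC$, (K3) and $|Dh|\le C\max|\nabla^{r-1}h|$ give $|Dh_\sC|\le C_\beta|\sC|\max G$. On $\sC^+$ the level $t$ contributes $\zeta(x_\sC)h+P_\sC h_\sC$ to $\zeta h-\mathsf c$. Arguing as for \eqref{eq:M}, we find for a bond $e$ at $x$
\begin{align*}
D(\zeta h-\mathsf c)(e)&=\lambda_eDh(e)+O(C_\beta\,\ell_e\Upsilon_x),\\
|\partial^\circ\mathsf c(x)|&\le C_\beta\Upsilon_x+C_\beta L^{-1}n_x^C\max_{|y-x|\le Cn_x}|\partial^\circ h(y)| .
\end{align*}
Here $\lambda_e\in[0,1]$. It equals $1$ beyond distance $3\beta L$ from $\square^c$, and $0$ within distance $\beta L/2$. Therefore
\begin{align*}
D(\cM Q_p+W)&=\theta\lambda\,Dw+(1-\theta\lambda)\,D\cM Q_p+O(C_\beta\,\theta\ell\,\Upsilon),\\
\partial\cM Q_p+\partial^\circ W&=\theta\zeta\,\partial^\circ w+(1-\theta\zeta)\,\partial\cM Q_p+(\zeta h-\mathsf c)\,\partial^\circ\theta-\theta\,\partial^\circ\mathsf c .
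\end{align*}

We estimate the contributions of these terms to $L^{-d}\cE_\square$ separately.
\begin{itemize}
\item The terms with $w$ contribute at most $E+o(1)$, by \eqref{eq:w}.
\item The terms with $\cM Q_p$ contribute at most $C\beta+o(1)$, by \eqref{eq:M}.
\item On $\{\theta_1>0\}$ we have $\|\zeta h-\mathsf c\|_2\le CL^rY+\log^CL$. So the derivative of $\theta_1$ contributes $o(1)$. Further, $|\partial^\circ Y|\le L^{-r}\|\partial^\circ w\|_2$, so the derivative of $\vartheta(Y)$ contributes at most $C\gamma^2+o(1)$.
\item The last term in the bound on $\partial^\circ\mathsf c$ contributes $o(1)$.
\end{itemize}
By the triangle inequality for $\cE_\square^{1/2}$, it remains to show that, for fixed $\beta$, the quantity $\E[\theta^2\|\Upsilon\|_2^2]$ is arbitrarily small when $\gamma$ is small and $L$ is large.

\textsc{Step 5: interpolation.} On $\{\theta>0\}$ we have $\|\Upsilon\|_2\le L^C$. So we may restrict to the event of Lemma~\ref{lem:LD}, with a large exponent. On it, H\"older's inequality gives $\|\Upsilon\|_2\le C\|G\|_{s'}$, where $G$ is restricted to distance at least $\beta L/3$ from $\square^c$.

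Apply Lemma~\ref{lem:korn} to $h-\varphi_\rho*h$ with $\rho=\alpha L$, where $\alpha$ is small compared with $\beta$. By Young's inequality,
\[
\|G\|_{s'}\le C_\alpha\big(Y+o(1)\big)+C\alpha^{1-d(1/s-1/s')}\|Dh\|_s ,
\]
where $Dh$ is restricted to distance at least $\beta L/4$ from $\square^c$. By \eqref{eq:M} and H\"older's inequality, on the same event,
\[
\|Dh\|_s^2\le C+CL^{-d}\sum_e\nu_e^{-C_3}\one_{\{\nu_e\le\log^2L\}}|Dw(e)|^2 ,
\]
where $\nu_e$ is the value of $\nu$ at the location of $e$. Take $C_3$ large and apply \eqref{eq:coer} to $w$ on each event $\{\nu_e=n\}$. Only derivatives in $\square^\circ$ occur, so by \eqref{eq:w} the right side has bounded expectation. Since $Y\le\gamma$ on $\{\theta>0\}$, we conclude by choosing $\beta$, $\alpha$, $\gamma$ and $L$ in this order.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{The surface tension}
\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
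We first show that $\sigma_N$ converges. Fix $L$. Let $S$ consist of the $x\in\T$ having a coordinate that is at most $2r_0$ modulo $L$, or at least $L\lfloor N/L\rfloor$. Then $|S|\le CN^d(1/L+L/N)$, and $\T\setminus S$ consists of $\lfloor N/L\rfloor^d$ cubes that do not interact. Let $Z^0_L$ be the partition function of one cube with zero boundary values. The density $\rho_S$ of $\phi|_{S\setminus\{0\}}$ satisfies
\[
\rho_S(0)=e^{O(|S|)}\,(Z_L^0)^{\lfloor N/L\rfloor^d}/Z_N .
\]
By Lemma~\ref{lem:dens}, $\rho_S(0)\le C^{|S|}$. Since $\rho_S$ is log-concave and centred, Jensen's inequality and \eqref{eq:NS} give
\[
\log\rho_S(0)\ge\E\log\rho_S\ge-\E\,\mathcal N_S-\log\int e^{-\mathcal N_S}\ge-C|S|-CN^{d-1}\log N .
\]
As $Z_L^0$ converges when $N\to\infty$, we get $\limsup\sigma_N-\liminf\sigma_N\le C/L$. So $\sigma_N\to\sigma$ on $\cO$.

Next let $u_N,u_N'\to u\in\cO$. Apply Proposition~\ref{prop:loc} to the fields $v^p$ for the slopes $u_N$, along subsequences on which $a_N(u_N)$ converges, and use \eqref{eq:tile}. This gives $p\cdot a_N(u_N')p\le p\cdot a_N(u_N)p+o(1)$. By symmetry $a_N(u_N)-a_N(u_N')\to0$. Thus the $a_N$ are bounded and asymptotically equicontinuous. Every subsequence has a further subsequence converging locally uniformly to a continuous function, which must be the Hessian of $\sigma$. Finally $a_N\ge c$ by Corollary~\ref{cor:BL}.
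\end{proof}

\subsection{The central limit theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}(ii) and (iii)]
For (ii), write $\langle g,\phi\rangle=\langle D(D^*D)^{-1}g,D\phi\rangle$ and apply \eqref{eq:BL}. This also settles (iii) for $s=0$, so let $s=1$. Put $A=D^*\bar aD$, $f=A^{-1}g_N$ and $F=\langle g_N,\phi\rangle$. Then $\|Df\|\le C$. By (K4), $\|g_N\|\to0$ implies $\|\nabla Df\|\to0$.

\textsc{Step 1: $\limsup\E F^2\le1$.} Let $\Sigma(k)$, $k\neq 0$, be the symbol of the covariance operator of $\phi$. Take any $k_N\to0$ and $z_N\in\mathbb C^m$ with $z_N^*\Sigma(k_N)z_N=1$. Let $v_N=v^G$ for $G=\sum_xe^{\mathrm ik_N\cdot x}z_N\cdot\phi(x)$. By uniqueness, $v_N(x)=e^{\mathrm ik_N\cdot x}v_N(0)\circ T_x$. By \eqref{eq:ibp} and \eqref{eq:HS},
\[
\E\,\se_x(v_N)=1,\qquad p_N:=\E\,Dv_N(0)=\hat D(k_N)\Sigma(k_N)z_N .
\]
The vectors $p_N$ are bounded by \eqref{eq:Ls}. Expanding the plane wave to order $r$ and using (K4) shows that $p_N$ is within $C|k_N|$ of $\cV\otimes\mathbb C$. Apply Proposition~\ref{prop:loc}, and then \eqref{eq:tile} to the real and imaginary parts. We get $p^*\bar ap\le1$ for every limit point $p$ of $p_N$. As $z_N$ was arbitrary, $\Sigma\hat A\Sigma\le(1+o(1))\Sigma$ at $k_N$. This means
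\[
\Sigma(k)\le(1+o(1))\,\hat A(k)^{-1}\qquad\text{as }N\to\infty,\ k\to0 .
\]
By (ii), the frequencies $|k|\ge\kappa$ contribute at most $C\kappa^{-2r}\|g_N\|^2\to0$ to $\E F^2$. This proves the claim.

\textsc{Step 2: a nearly optimal vector field.} Fix $\ve>0$. It suffices to argue along subsequences. Apply Proposition~\ref{prop:loc} to $v^p$ for $p$ in a basis of $\cV$, with a common $L$. Extend the resulting real corrections $W[p]$ linearly in $p$. The quadratic form $L^{-d}\cE_\square(Q_p,W[p])-p\cdot\bar ap$ is at least $-o(1)|p|^2$ by \eqref{eq:tile}. It is at most $\ve$ on the basis. Hence it is at most $C\ve|p|^2$ for large $N$.

Tile all but a fraction $CL/N$ of $\T$ by cells. Translate the tiling so that the uncovered sites carry at most this fraction of $\cE(\cM f)\le C$. Let $p_\square$ be the orthogonal projection onto $\cV$ of the value of $Df$ at the centre of $\square$. By Taylor's formula and Assumption~\ref{ass:D},
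\begin{equation}\label{eq:taylor}
\sum_\square\sum_{x\in\square}\sum_ee^{-c|x-e|}\,|Df(e)-(p_\square)_e|^2\le C_L\|\nabla Df\|^2\to0 .
\end{equation}
Put $v=\cM f+\sum_\square W_\square[p_\square]$, a periodic vector field. In each cell write $f=Q_{p_\square}+(f-Q_{p_\square})$. Then \eqref{eq:ibp}, Lemma~\ref{lem:tile}, \eqref{eq:M2} and \eqref{eq:taylor} give
\[
\E(\sS v)^2=\cQ(v)\le\langle Df,\bar aDf\rangle+C\ve+o(1)=1+C\ve+o(1).
\]
Moreover $\E\|v-f\|^2\le C_L$. Since $\|g_N\|\to0$, it follows that $\langle g_N,v\rangle\to1$ in $L^2$.

\textsc{Step 3: conclusion.} By \eqref{eq:ibp}, $\E[F\,\sS v]=\E\langle g_N,v\rangle\to1$. With Steps 1 and 2 this yields $\limsup\E(F-\sS v)^2\le C\ve$. For $h$ bounded with bounded derivative, \eqref{eq:ibp} also gives
\[
\E\big[Fh(F)-h'(F)\big]=\E\big[(F-\sS v)\,h(F)\big]+\E\big[(\langle g_N,v\rangle-1)\,h'(F)\big].
\]
Letting $N\to\infty$ and then $\ve\to0$, the left side tends to $0$. Taking $h(y)=e^{\mathrm ity}$ shows that every limit law has characteristic function $e^{-t^2/2}$. Convergence of moments follows from log-concavity.
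\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (i), take $g_N$ to be $N^{-d/2-r}g(\cdot/N)$ minus its mean. Then $\|g_N\|=O(N^{-r})$, and $\langle g_N,A^{-1}g_N\rangle\to\int g\cdot\bar L^{-1}g$ by Fourier series. For (ii), take $g=n^{-d/2}D^*h(\cdot/n)$, so that $\|g\|=O(n^{-r})$. The multiplier $\hat D\hat A^{-1}\hat D^*$ is bounded. So $\langle g,A^{-1}g\rangle$ tends to the stated variance as $N\to\infty$ and then $n\to\infty$. Apply Theorem~\ref{thm:main}(iii) along a diagonal sequence $N(n)$.
\end{proof}

\subsection{The examples}
\begin{lemma}\label{lem:adm}
If $\cV=\R^J$, then every $u\in\prod_jI_j$ is admissible.
\end{lemma}

\begin{proof}
We may take $u=0$. Let $p\in\prod_jI_j$, and let $\chi_k$ be cutoffs as in Lemma~\ref{lem:glue}, at scales $4^k\rho$ with $\rho$ large. By (K3), $\psi=n^{-1}\sum_{k=1}^n\chi_kQ_p$ satisfies $D\psi=tp+O(|p|/n)$ with $t(x)\in[0,1]$, and $D\psi=p$ on $B_\rho$. For large $n$ all its bond variables are interior.

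Since $e^{-V_j}$ is integrable, there is a point $b_j$ near which $V_j$ is not finite and affine. If $b_j\in I_j$, take $p=b_je_j$. Otherwise $b_j$ is an endpoint, say $b_j>0$. Let $w=D_j^*\delta_0/\|D_j^*\delta_0\|^2$. Then $D_jw(0)=1$, and $|D_jw(x)|<1$ for $x\ne0$ by the Cauchy--Schwarz inequality. Take $p=(b_j-\ve)e_j$ and $\psi_j=\psi+\ve w$ with $\ve$ small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ex}]
For \eqref{eq:spheres} use $a_1,\dots,a_d$ as lattice basis and put $\phi_i=a_i\cdot\phi$. The components of $D\phi$ are $\nabla_i\phi_i$ and translates of $(\nabla_i-\nabla_j)(\phi_i-\phi_j)$. So each $\mathsf s_{ij}=\nabla_i\phi_j+\nabla_j\phi_i$ is a local function of $D\phi$. The identity
\[
2\nabla_i\nabla_j\phi_k=\nabla_i\mathsf s_{jk}+\nabla_j\mathsf s_{ik}-\nabla_k\mathsf s_{ij}
\]
gives Assumption~\ref{ass:D} with $r=1$. The space $\cV$ is isomorphic to the symmetric matrices, so it has dimension $d(d+1)/2=J$.

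For \eqref{eq:hives}, let $S_a$ denote the shift by $a$. Then $\nabla_c=-S_c(\nabla_a+S_a\nabla_b)$. So $\nabla_a^2$, $\nabla_a\nabla_b$ and $\nabla_b^2$ are local functions of $D$. Assumption~\ref{ass:D} holds with $r=2$, and $\cV=\R^3$.

Lemma~\ref{lem:adm} therefore applies to both models. For the statements about $\phi(x)$ take $g=(\delta_x-\delta_0)z$ with $|z|=1$. By (K4), $\langle g,A^{-1}g\rangle$ is bounded for $d\ge3$ and of order $\log|x|$ for $d=2$. In the latter case the normalised function has norm of order $(\log|x|)^{-1/2}\to0$, so Theorem~\ref{thm:main}(iii) applies.
\end{proof}

\appendix
\section{A discrete Korn inequality}\label{sec:korn}
\begin{proof}[Proof of Lemma~\ref{lem:korn}]
Products of kernels denote convolutions. For dyadic $n$ let $b_n$ be the $(r+2)$-nd power of the uniform distribution on $\{0,\dots,n-1\}^d$. Then $|\nabla^lb_n|\le Cn^{-d-l}$ for $l\le r+1$. Also $b_{2n}=b_n\pi_n$ for a probability kernel $\pi_n$ supported in $B_{Cn}$. For any probability kernel $\pi$ supported in $B_{Cn}$ we can write $\delta_0-\pi=\sum_ik_i\nabla_i$, with kernels $k_i$ supported in $B_{Cn}$ and of $\ell^1$ norm at most $Cn$.

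Put $\varphi_n=\delta_0-(\delta_0-b_n)^{r+1}$. Then $\varphi_1=\delta_0$ and $|\nabla^l\varphi_n|\le Cn^{-d-l}$. Moreover
\[
\varphi_n-\varphi_{2n}=b_n(\delta_0-\pi_n)\sum_{i=0}^r(\delta_0-b_n)^i(\delta_0-b_{2n})^{r-i}=b_n\,k\,\nabla^{r+1},
\]
where the kernels $k$ have $\ell^1$ norm at most $Cn^{r+1}$. Insert $\nabla^{r+1}=A_1\nabla D$. Then $\nabla^l(\varphi_n-\varphi_{2n})\phi$ is the convolution of $D\phi$ with a kernel supported in $B_{Cn}$ and bounded by $Cn^{r-l-d}$. Let $\varphi_\rho=\varphi_{n_1}$ for a dyadic $n_1\asymp\rho$. Summing over $n<n_1$ and using $n^{r-l-d}\le C\rho^{r-l-1}n^{1-d}$ gives the claim for $\phi-\varphi_\rho*\phi$.

Let $f=\varphi_\rho*\phi$. Then $Df$ and $\nabla^{r+1}f$ are convolutions of $D\phi$ with kernels supported in $B_{C\rho}$, bounded by $C\rho^{-d}$ and $C\rho^{-d-1}$ respectively. Let $Q$ be the discrete Taylor polynomial of $f$ at $0$ of degree $r$, and set $P_\rho\phi=Q-Q_{DQ}\in\cP$. By Taylor's formula, on $B_{2\rho}$ the quantities $\nabla^l(f-Q)$ and $\nabla^lQ_{DQ}$ are linear combinations of the $D\phi(e)$, $|e|\le C\rho$. Their coefficients are at most $C\rho^{r-l-d}\le C\rho^{r-l-1}(1+|e-x|)^{1-d}$. This gives the claim for $\phi-P_\rho\phi$.
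\end{proof}

\end{document}
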